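\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}

\title{\bf Log-concavity and negative dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Pemantle proposed a list of operations that a theory of negative dependence should allow:
products, projections, conditioning, external fields, partial symmetrization, truncation
and log-concave rank rescaling.
He left open whether these requirements are compatible with negative association.
The strongly Rayleigh measures of Borcea, Br\"and\'en and Liggett allow all but the last two.
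We show that the whole list is compatible.
Every measure obtained from independent Bernoulli variables by these operations, in any order,
is negatively associated and has an ultra-log-concave rank sequence.
The proof is elementary and rests on a multivariate log-concavity inequality for networks.
It follows that the symmetric exclusion process with reservoirs remains negatively associated
when its population is conditioned to stay in an interval.
We also show that every log-concave rank rescaling of a strongly Rayleigh measure is negatively associated.
\end{abstract}

\section{Introduction}
\hspace*{\parindent}
A sequence $\{q(k)\}_{k\in\Z}$ of nonnegative numbers will be called {\it log-concave} if
$$q(k)q(k+i+j)\le q(k+i)q(k+j)\qquad (k\in\Z,\ i,j\ge 0).$$
This amounts to $q(k-1)q(k+1)\le q(k)^2$ together with the absence of internal zeros.
Finite sequences are extended by zeros.
We shall use the classical fact that convolution preserves log-concavity.
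A sequence $r_0,\ldots,r_n$ is {\it ultra-log-concave} ({\bf ULC($n$)})
if $\{r_k/\binom nk\}$ is log-concave.

Liggett~\cite{Lig97} proved that convolving a ULC($m$) sequence with a ULC($n$) sequence
gives a ULC($m+n$) sequence.
Wang and Yeh~\cite{WY07} placed his argument in a general theory of
transformations that preserve log-concavity,
based on a coefficientwise condition which they named LC-positivity.
Liggett's theorem had been conjectured by Pemantle~\cite{Pem00}
as a test case for a larger problem, which we now describe.

Let $X=(X_1,\ldots,X_n)$ be a random vector.
It is {\it negatively associated} ({\bf NA}) if $\Cov(f(X),g(X))\le 0$
whenever $f$ and $g$ are increasing functions of disjoint sets of coordinates.
Suppose that $X$ has law $\mu$ on $\{0,1\}^n$, and write $|X|=\sum X_i$.
The {\it rank sequence} of $\mu$ is $r_k=\mu(|X|=k)$.
Pemantle asked for a class of NA measures that is closed under the following operations
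(see \cite[Sections 2.1 and 3]{Pem00} and \cite[Section 6.2.3]{Pem12}).
\begin{enumerate}
\item[(P1)] Products, relabelings, and projections onto a set of coordinates.
\item[(P2)] Conditioning on the value of a coordinate, and {\it external fields},
which multiply $\mu(x)$ by $\prod w_i^{x_i}$ with $w_i\ge 0$.
\item[(P3)] {\it Partial symmetrization}, which exchanges two given coordinates
with a given probability $\theta$, independently of $X$.
\item[(P4)] {\it Rank rescaling}, which multiplies $\mu(x)$ by $q(|x|)$ with $q$ log-concave.
This includes {\it truncation}, that is, conditioning on $a\le |X|\le b$.
\item[(P5)] Limits, with $n$ fixed.
\end{enumerate}
In (P2) and (P4) the new measure must be nonzero, and it is then normalized.
Operations (P3) and (P5) generate full symmetrization and the symmetric exclusion process.

Denote by $\N$ the smallest class that contains the probability measures on $\{0,1\}$
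and is closed under (P1)--(P5).
The requirements can all be met if and only if every member of $\N$ is NA.
Pemantle obtained a negative regression property for a subclass of $\N$ \cite[Theorem 3.1]{Pem00}.
He left open whether rank rescaling is compatible with negative association, even without (P3).

The main advance since then is the theory of Borcea, Br\"and\'en and Liggett~\cite{BBL09}.
A polynomial is {\it stable} if it has no zero with all variables in the open upper half-plane,
and $\mu$ is {\it strongly Rayleigh} if its generating polynomial is stable.
Strongly Rayleigh measures are NA, have ULC rank sequences,
and are closed under (P1), (P2), (P3) and (P5).
The larger class of Lorentzian polynomials~\cite{BH20} accommodates (P4) and yields ultra-log-concavity.
However, it yields only $P(X_i=X_j=1)\le 2P(X_i=1)P(X_j=1)$, and the factor $2$ cannot be removed in that class.
Another extension, the G{\aa}rding polynomials of Fang and Ma~\cite{FM26},
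gives pairwise negative correlation, and gives negative association in the homogeneous case.
Kahn and Neiman~\cite{KN12} proved conditional negative association
for competing urns with identically distributed balls.
The difficulty in Pemantle's problem comes from alternating (P3) with (P4),
as two examples indicate.

\begin{ex}\label{ex1}
Truncate three fair coins to $|X|\le 2$.
The rank polynomial $1+3z+3z^2$ has nonreal zeros,
so the resulting measure is not strongly Rayleigh.
Thus {\rm (P4)} takes us outside the theory of stable polynomials.
\end{ex}

\begin{ex}\label{ex2}
Start from the generating polynomial $(z_1+z_3)(z_2+z_4)$ and
exchange the first two coordinates with probability $1/2$.
Up to a constant we obtain $f=2z_1z_2+2z_3z_4+(z_1+z_2)(z_3+z_4)$, and
$$\partial_1f\,\partial_2f-f\,\partial_1\partial_2f=(z_3-z_4)^2 .$$
This has a negative coefficient.
Thus after {\rm (P3)} negative correlation no longer holds coefficientwise,
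as an argument in the style of LC-positivity would require.
\end{ex}

The main result of this paper, Theorem~\ref{main}, is that every member of $\N$ is NA.
To prove it we represent the operations by networks with two kinds of nodes,
and establish an inequality for all such networks, including those with cycles.
This freedom allows us to take a network apart starting from any terminal,
whatever the order in which it was built.
In Section 3 we give applications,
and treat the rank rescalings of arbitrary strongly Rayleigh measures.

\section{Theorems}
\hspace*{\parindent}
We begin with two lemmas, one for each kind of node.
The first is a variant of Efron's monotonicity theorem~\cite{Efr65}.
For a function $\Phi$ on $\Z^2$ write $\Phi_n=\sum_{s+t=n}\Phi(s,t)$.

\begin{lem}\label{efron}
Let $I\subseteq\Z$ be a nonempty interval.
Let $\Phi$ and $\Psi$ be summable functions on $\Z^2$
that are positive on $I\times\Z$ and zero elsewhere.
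Suppose that
\begin{itemize}
\item[(a)] $\Phi(s,t+1)\Phi(s+1,t-1)\le\Phi(s,t)\Phi(s+1,t)$ for all $s,t$;
\item[(b)] $\Phi(s+1,t)\Phi(s-1,t+1)\le\Phi(s,t)\Phi(s,t+1)$ for all $s,t$;
\item[(c)] $\Psi/\Phi$ is nonincreasing in each variable on $I\times\Z$.
\end{itemize}
Then $\Phi_n\Psi_{n+1}\le\Phi_{n+1}\Psi_n$ for all $n$.
\end{lem}
\begin{proof}
Let $(S_n,T_n)$ have law proportional to $\Phi$ on the line $s+t=n$.
By (a), the ratio $P(S_{n+1}=s)/P(S_n=s)$ is nondecreasing on $I$.
By (b), so is $P(S_n+1=s)/P(S_{n+1}=s)$,
and any value of $S_n+1$ outside $I$ lies above $I$.
Hence $S_n\le S_{n+1}\le S_n+1$ in the stochastic order.
If the variables are coupled through their quantile functions, these inequalities hold almost surely.
Then $S_n\le S_{n+1}$ and $T_n\le T_{n+1}$.
Since $\Psi_n/\Phi_n$ is the expectation of $(\Psi/\Phi)(S_n,T_n)$, the result follows from (c).
\end{proof}

We say that six nonnegative numbers $p_{kl}=p_{lk}$, indexed by the pairs in $\{0,1,2,3\}$,
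satisfy the {\it triangle condition} if each of
$$\sqrt{p_{01}p_{23}},\qquad\sqrt{p_{02}p_{13}},\qquad\sqrt{p_{03}p_{12}}$$
is at most the sum of the other two.
This is the known condition for $\sum p_{kl}z_kz_l$ to be Lorentzian (see~\cite{BH20}),
although we shall not use that fact.

\begin{lem}\label{gate}
Let $\{p_{kl}\}$ satisfy the triangle condition.
Let $D_1,D_2,D_3$ and $D_{12},D_{13},D_{23}$ be real numbers, with $D_{kl}=D_{lk}$, such that
\begin{equation}\label{split}
p_{23}D_1+p_{13}D_2+p_{12}D_3<0<p_{01}D_{23}+p_{02}D_{13}+p_{03}D_{12}.
\end{equation}
Then there are an ordering $k,l,m$ of $1,2,3$ and numbers $\xi,\eta\ge 0$ such that
\begin{equation}\label{simple}
\xi D_l+\eta D_m<0<\xi D_{kl}+\eta D_{km}.
\end{equation}
\end{lem}
\begin{proof}
Suppose that (\ref{simple}) never holds.
Taking $\eta=0$, we see that $D_l<0$ implies $D_{kl}\le 0$ for $k\ne l$.
By (\ref{split}) we may assume that $D_1<0$, so that $D_{12},D_{13}\le 0$.
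Then (\ref{split}) gives $D_{23}>0$, and hence $D_2,D_3\ge 0$.

Put $\kappa=|D_1|D_{23}>0$.
If $D_2|D_{13}|<\kappa$, there is a $\xi>0$ with $D_2<\xi|D_1|$ and $\xi|D_{13}|<D_{23}$.
This is (\ref{simple}) with $(k,l,m)=(3,1,2)$ and $\eta=1$.
Therefore $D_2|D_{13}|\ge\kappa$, and likewise $D_3|D_{12}|\ge\kappa$.
Now (\ref{split}) and the Cauchy--Schwarz inequality give
\begin{align*}
p_{01}p_{23}\,\kappa
&>(p_{13}D_2+p_{12}D_3)(p_{02}|D_{13}|+p_{03}|D_{12}|)\\
&\ge\left(\sqrt{p_{02}p_{13}}+\sqrt{p_{03}p_{12}}\right)^2\kappa,
\end{align*}
which contradicts the triangle condition.
\end{proof}

We now define networks.
A {\it node} has a nonempty finite set of {\it ports},
and gives a weight to each assignment of integers $x_p$ to its ports.
\begin{itemize}
\item A {\it junction} has an integer $d$ and a summable log-concave sequence $q_p$ for each port.
Its weight is $\prod_pq_p(x_p)$ if $\sum_px_p=d$, and is $0$ otherwise.
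\item A {\it gate} has four ports $0,1,2,3$ and numbers $p_{kl}$ satisfying the triangle condition.
Its weight is $p_{kl}$ if $x_k=x_l=1$ and the other two values are $0$.
All other assignments have weight $0$.
\end{itemize}
A {\it network} consists of finitely many nodes and some disjoint pairs of ports, called {\it links}.
Each link $\{p,p'\}$ carries an integer $c$ and imposes the constraint $x_p+x_{p'}=c$.
The set $T$ of unlinked ports is the set of {\it terminals}.
For $x\in\Z^T$, the {\it partition function} $Z(x)$ is the product of the node weights,
summed over all values of the linked ports that satisfy the constraints.

The function $Z$ is summable, and it factors over the connected components of the network.
On the support of $Z$, the sum of the terminal values in each component is a constant
determined by its nodes and links.
We call these equations the {\it conservation laws}.
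Write $e_t$ for the unit vector of the terminal $t$.
Our first theorem extends log-concavity to several variables.

\begin{thm}\label{rhombus}
Let $u,v,o$ be terminals of a network, with $o\notin\{u,v\}$ and possibly $u=v$.
Put $\alpha=e_u-e_o$ and $\beta=e_v-e_o$.
Then for all $x\in\Z^T$ and all integers $i,j\ge 0$,
\begin{equation}\label{R}
Z(x)\,Z(x+i\alpha+j\beta)\le Z(x+i\alpha)\,Z(x+j\beta).
\end{equation}
\end{thm}

We write $R(u,v\,|\,o)$ for the statement that (\ref{R}) holds for all $x$ when $i=j=1$.
For $u\ne v$ these are the rhombus inequalities for $\log Z$;
see~\cite{Bra10} for their role in the theory of stable polynomials.
Each of them is preserved when $Z$ is multiplied by a log-concave function of one terminal value.

\begin{proof}
We use induction on the number $g$ of gates.
Thus we assume the theorem for all networks with fewer than $g$ gates, which is no assumption if $g=0$.
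We may suppose that no node has weight identically zero.

\medskip\noindent{\it Step 1. Reduction to soft networks.}
A {\it cage} around a gate consists of four three-port junctions and one four-port junction, the {\it hub}.
Each three-port junction has one link to the gate and one link to the hub.
Its third port is called {\it outer}.
A network is {\it soft} if its gates lie in pairwise disjoint cages,
all junctions outside the cages have two or three ports,
and all sequences $q_p$ are strictly positive.
The junctions outside the cages are called {\it free}.

Every gate can be put in a cage without changing $Z$.
Take all new constants $c$ and $d$ to be $0$.
Give both ends of each link to the hub the indicator sequence of $\{0\}$,
and give the other new ports the indicator sequence of $\{-1,0,1\}$.
The outer ports then copy the ports of the gate and take over their roles.

A free junction with more than three ports can be split into two smaller junctions joined by a link.
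We give the two new ports the indicator sequence of $[-M,M]$, and recover $Z$ as $M\to\infty$.
A junction with one port can be given a second port, a new terminal whose value is held at $0$.
Finally, convolve every $q_p$ with $\{\ep^{|k|}\}$, where $0<\ep\le 1/2$.
The sequences become positive and remain summable and log-concave.
We recover $Z$ as $\ep\to 0$ by dominated convergence.
Since (\ref{R}) passes to limits, it suffices to treat soft networks with at most $g$ gates.
For these we use a second induction, on the number of free three-port junctions.

Let $i,j\ge 1$, the other cases being trivial.
If $u,v,o$ do not lie in one component, the left side of (\ref{R}) vanishes
by the conservation law for the component of $o$.
So we may assume that the network is connected.
Because of the hubs, its junctions remain connected when the gates are ignored.
It follows that $Z(x)>0$ whenever $x$ obeys the conservation law.
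Indeed, choose an assignment of positive weight at each gate
and arbitrary values on the remaining links outside a spanning tree of the junctions,
and then solve for the values on the tree.
By positivity, (\ref{R}) follows by multiplying instances of $R(u,v\,|\,o)$.
We now prove the latter.

\medskip\noindent{\it Step 2. Removing the node at $u$.}
Suppose that $u$ is a port of a two-port junction.
If this junction is the whole network, the claim is immediate.
Otherwise we delete it.
The old partition function is a translate of the new one, multiplied by a log-concave function of $x_u$.
Repeating this, we may assume that $u$ belongs to a three-port junction $J$.

We may also assume that the other two ports of $J$ are linked to ports $\sigma,\tau$ of other nodes.
If $J$ is in a cage this is automatic, and we let $\sigma$ be the port of the gate.
If $J$ is free, we insert a two-port junction at each of the two ports,
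sharing the sequence $q_p$ among the resulting three ports as three factors $q_p^{1/3}$.

Delete $J$, and let $Z'$ be the partition function of the remaining network,
which has terminals $\sigma,\tau$ in place of $u$.
There are an integer $d'$ and positive log-concave sequences $h_1,h_2$ such that
$$Z(x_u,\ldots)=q_u(x_u)\sum_{s+t=x_u-d'}W(s,t,\ldots),$$
where $W(s,t,\ldots)=h_1(s)h_2(t)Z'(s,t,\ldots)$ and $s,t$ are the values at $\sigma,\tau$.
The factor $q_u(x_u)$ can be ignored.
Put $w=v$ if $v\ne u$, and $w=\tau$ if $v=u$.
Fix the values of the terminals other than $\sigma,\tau,o$.
Let $\Phi(s,t)$ be the value of $W$ when the value at $o$ is determined by the total sum,
and let $\Psi(s,t)$ be its value at the same point shifted by $e_w-e_o$.
What we must prove is
\begin{equation}\label{goal}
\Phi_n\Psi_{n+1}\le\Phi_{n+1}\Psi_n .
\end{equation}
Provided that the supports are as in Lemma~\ref{efron},
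its hypotheses (a), (b) and (c) follow from the four statements
\begin{equation}\label{four}
R(\sigma,o\,|\,\tau),\qquad R(\tau,o\,|\,\sigma),\qquad R(\sigma,w\,|\,o),\qquad R(\tau,w\,|\,o)
\end{equation}
for $Z'$.

\medskip\noindent{\it Step 3. The junction $J$ is free.}
The remaining network is soft, and the second induction gives (\ref{R}) for it and for its components.
If it is connected, then $\Phi$ and $\Psi$ are positive, and Lemma~\ref{efron} applies with $I=\Z$.

Otherwise it has two components, one containing $\sigma$ and the other $\tau$.
Choose the names so that $o$ lies with $\tau$.
If $w$ also lies with $\tau$, then one and the same value of $s$ contributes to all four sums in (\ref{goal}),
and (\ref{goal}) follows from $R(\tau,w\,|\,o)$.
If $w$ lies with $\sigma$, then $\Phi$ is supported on a line $s=s_0$ and $\Psi$ on the line $s=s_0-1$.
Thus $\Phi_n=Af(n-s_0)$ and $\Psi_n=Bf(n-s_0+1)$, where $A,B$ are constants
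and $f$ is $h_2$ times the partition function of the component of $\tau$.
The sequence $f$ is log-concave by $R(\tau,\tau\,|\,o)$, and (\ref{goal}) follows.

\medskip\noindent{\it Step 4. The junction $J$ lies in the cage of a gate $G$.}
Number the ports of $G$ so that $\sigma$ is port $0$.
The only junction adjacent to $J$ was the hub, so the remaining junctions are still connected.
By the argument in Step 1, $\Phi$ and $\Psi$ are positive exactly on $I\times\Z$,
where $I\subseteq\{0,1\}$ is the set of values that $G$ permits at $\sigma$.
It remains to verify (\ref{four}).

The statement $R(\tau,o\,|\,\sigma)$ is trivial, since its left side involves two values of $x_\sigma$ that differ by $2$.
In $R(\tau,w\,|\,o)$ the value $x_\sigma$ is fixed, and a gate with one fixed value is a junction.
Explicitly, let $\{k,l,m\}=\{1,2,3\}$ and use sequences supported on $\{0,1\}$.
For $x_\sigma=0$ take $d=2$, $q_k(0)=p_{lm}$ and $q_k(1)=1$.
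For $x_\sigma=1$ take $d=1$, $q_k(0)=1$ and $q_k(1)=p_{0k}$.
Hence $R(\tau,w\,|\,o)$ holds by induction on $g$.

The other two statements have the form $R(\sigma,v'\,|\,o')$ with $\sigma,v',o'$ distinct,
and they need proof only at points $x$ with $x_\sigma=0$.
Delete $G$.
This leaves a network with at most $g-1$ gates and three new terminals $1',2',3'$,
where $k'$ was linked to port $k$ with constant $c_k$.
For $S\subseteq\{1,2,3\}$ and $\delta\in\{0,1\}$, let $F^\delta_S$ be its partition function at the following point.
The value at $k'$ is $c_k$ if $k\in S$ and $c_k-1$ otherwise;
the value at $v'$ is $x_{v'}+\delta$;
the value at $o'$ is determined by the total sum;
and the other values are those of $x$.
Put
\begin{align*}
A^\delta&=p_{23}F^\delta_1+p_{13}F^\delta_2+p_{12}F^\delta_3,\\
B^\delta&=p_{01}F^\delta_{23}+p_{02}F^\delta_{13}+p_{03}F^\delta_{12}.
\end{align*}
These are the values of $Z'$ with $0$ and with $1$ at $\sigma$, respectively.
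We have to show that $A^0B^1\le A^1B^0$.

If this fails, there is a $\la>0$ with $A^1<\la A^0$ and $B^1>\la B^0$.
The numbers $D_S=F^1_S-\la F^0_S$ then satisfy (\ref{split}).
Take $k,l,m,\xi,\eta$ from Lemma~\ref{gate}, and put
$$\tilde A^\delta=\xi F^\delta_l+\eta F^\delta_m,\qquad
\tilde B^\delta=\xi F^\delta_{kl}+\eta F^\delta_{km}.$$
By (\ref{simple}), $\tilde A^1<\la\tilde A^0$ and $\tilde B^1>\la\tilde B^0$.
Hence $\tilde A^0\tilde B^1>\tilde A^1\tilde B^0$.

Now link $l'$ and $m'$, with the constants $c_l$ and $c_m$, to a new two-port junction with $d=1$.
Let its sequences be supported on $\{0,1\}$, with $q_l(0)=\xi$, $q_m(0)=\eta$ and $q_l(1)=q_m(1)=1$.
The resulting network has at most $g-1$ gates, so it satisfies $R(k',v'\,|\,o')$.
This says that $\tilde A^0\tilde B^1\le\tilde A^1\tilde B^0$, a contradiction.
Thus (\ref{four}) holds, and Lemma~\ref{efron} completes the proof.
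\end{proof}

We next pass from pairs of coordinates to negative association.
The following lemma is the argument of Feder and Mihail~\cite{FM92}, adapted to integer variables.
A {\it threshold event} of $X_i$ is an event $\{X_i\ge t\}$.

\begin{lem}\label{FM}
Let $\F$ be a family of finitely supported probability measures on $\Z^T$,
each with constant coordinate sum.
Suppose that
\begin{itemize}
\item[(a)] $\F$ is closed under conditioning on a threshold event or its complement,
whenever this has positive probability;
\item[(b)] under each member of $\F$, threshold events of distinct coordinates have nonpositive covariance.
\end{itemize}
Then each member of $\F$ is NA.
Moreover, if $g$ is an increasing function of the coordinates other than $X_i$,
then $E[g\mid X_i=t]$ is nonincreasing in $t$.
\end{lem}
\begin{proof}
We first prove the last assertion, by induction on the size of the support.
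Let $t'<t$ be consecutive values in the support of $X_i$.
By (a) we may assume that they are its only values.
Let $P$ and $P'$ be the conditional laws given $X_i=t$ and $X_i=t'$, with expectations $E$ and $E'$.
By (b), $P(B)\le P'(B)$ for every threshold event $B$ of another coordinate.

If $P$ is concentrated at one point $x$, it follows that $X_j\ge x_j$ for all $j\ne i$ almost surely under $P'$.
So $Eg\le E'g$.
Otherwise, note that $\sum_j\Cov_P(g,X_j)=0$, and that under $P$ each $X_j$ is a constant
plus a sum of indicators of threshold events of probability strictly between $0$ and $1$.
One such event $B$ therefore has $\Cov_P(g,1_B)\ge 0$, that is, $E[g\mid B]\ge E[g\mid B^c]$.
It does not belong to $X_i$, so
\begin{align*}
Eg&\le P'(B)E[g\mid B]+P'(B^c)E[g\mid B^c]\\
&\le P'(B)E'[g\mid B]+P'(B^c)E'[g\mid B^c]=E'g .
\end{align*}
The second inequality is the induction hypothesis, and terms with $P'(B^c)=0$ are omitted.

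We prove NA by the same induction.
Let $f$ and $g$ be increasing functions of the coordinates in $A$ and outside $A$, respectively.
We may assume that some coordinate in $A$ is not constant.
By what was just proved, $\Cov(f,X_j)\le 0$ for $j\notin A$.
Hence $\sum_{i\in A}\Cov(f,X_i)\ge 0$.
So some nonconstant indicator $Y$ of a threshold event of a coordinate in $A$ has $\Cov(f,Y)\ge 0$.
Also $\Cov(g,Y)\le 0$.
In the identity
$$\Cov(f,g)=E\,\Cov(f,g\mid Y)+\Cov(E[f\mid Y],E[g\mid Y]),$$
the first term is nonpositive by induction.
The second is nonpositive because $Y$ takes two values and the two conditional expectations move in opposite directions.
\end{proof}

When $Z$ has finite support, there are two simple ways to modify a network.
We can {\it reweight} a terminal $t$, multiplying $Z$ by a log-concave function of $x_t$,
by attaching a two-port junction.
We can also {\it merge} several terminals into one that carries their sum.
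For this we link them to a junction with one extra port,
whose sequences are indicators of a long enough interval.
In both cases the new constants $c$ and $d$ are $0$.

\begin{prop}\label{netNA}
If the partition function $Z$ of a network is nonzero and has finite support,
then the probability measure proportional to $Z$ satisfies both conclusions of Lemma~\ref{FM}.
\end{prop}
\begin{proof}
The family of these measures satisfies (a), by reweighting.
To check (b) for terminals $u\ne v$, merge all other terminals into one terminal $o$.
(If there are none, then $X_u+X_v$ is constant and (b) is clear.)
By Theorem~\ref{rhombus}, the joint law $\pi$ of $(X_u,X_v)$ satisfies
$\pi(x,y)\pi(x',y')\le\pi(x',y)\pi(x,y')$ for $x<x'$ and $y<y'$.
Summing over $x<s\le x'$ and $y<t\le y'$ gives (b).
\end{proof}

We can now answer Pemantle's question.

\begin{thm}\label{main}
Let $\mu\in\N$ be a measure on $\{0,1\}^n$. Then
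\begin{enumerate}
\item[(i)] $\mu$ is negatively associated, and remains so after any sequence of the operations {\rm (P1)--(P5)};
\item[(ii)] the rank sequence of $\mu$ is {\rm ULC($n$)};
\item[(iii)] the laws $\mu(\,\cdot\mid |X|=k)$, where defined, are stochastically increasing in $k$.
\end{enumerate}
\end{thm}
\begin{proof}
Say that a network {\it represents} $\mu$ if it has terminals $1,\ldots,n,o$,
and if $(X_1,\ldots,X_n)$ has law $\mu$ under the probability measure proportional to $Z$.
Then $X_o=d-|X|$ for some constant $d$, and $Z$ has finite support.
A measure on $\{0,1\}$ is represented by a two-port junction.
We check that (P1)--(P4) preserve representability.

For a product, take the disjoint union of the two networks and merge their terminals $o$.
For a projection, merge the discarded terminals with $o$.
Relabeling is trivial.
For (P2), reweight the terminals $1,\ldots,n$.
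For (P4), reweight $o$ by $q(d-x_o)$.

For (P3), link the two given terminals to ports $0$ and $1$ of a new gate, with $c=1$.
Let ports $2$ and $3$, respectively, take their places, and set
$$p_{01}=p_{23}=1,\qquad p_{12}=p_{03}=1-\theta,\qquad p_{13}=p_{02}=\theta .$$
The inputs $(0,0)$ and $(1,1)$ pass through unchanged, with weight $1$.
The inputs $(1,0)$ and $(0,1)$ are kept with weight $1-\theta$ and exchanged with weight $\theta$.
The three square roots in the triangle condition are $1$, $\theta$ and $1-\theta$, so the condition holds.

Each of (P1)--(P4) is continuous on the open set where it is defined.
The limits of representable measures therefore form a class closed under (P1)--(P5), and this class contains $\N$.
For a representable measure, Proposition~\ref{netNA} gives NA, and applied to the coordinate $X_o$ it gives (iii).
Both properties pass to limits. This proves (i) and (iii).

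Merging the terminals $1,\ldots,n$ and applying Theorem~\ref{rhombus} with $u=v$
shows that the rank sequence $\{r_k\}$ is log-concave.
This also passes to limits, so $\{r_k\}$ has no internal zeros.
Now apply (P3) with $\theta=1/2$ to all pairs of coordinates, over and over.
In the limit we obtain the full symmetrization of $\mu$, which thus belongs to $\N$.
It gives mass $\rho_k=r_k/\binom nk$ to each point of rank $k$.
If $\rho_{k-1}>0$, condition $n-2$ coordinates to have prescribed values with $k-1$ ones.
Negative correlation of the other two reads $\rho_{k-1}\rho_{k+1}\le\rho_k^2$.
This proves (ii).
\end{proof}

\section{Applications}
\hspace*{\parindent}
We first return to the results on sequences from which we started,
and then turn to measures that lie outside the strongly Rayleigh class.

\begin{rem}
An exchangeable measure with a {\rm ULC($n$)} rank sequence is a rank rescaling of $n$ fair coins.
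By Theorem~\ref{main}~(ii), these are exactly the exchangeable members of $\N$.
Applying (ii) to the product of two of them recovers Liggett's theorem.
\end{rem}

For $A\subseteq\{1,\ldots,n\}$ write $N_A=\sum_{i\in A}X_i$.
In the terminology of~\cite{WY07}, a triangle $\{a(m,k)\}$ is {\it double PLC}
if $\sum_ka(m,k)x_ky_{m-k}$ is log-concave in $m$ for all log-concave $\{x_k\}$ and $\{y_k\}$.

\begin{cor}\label{blocks}
Let $\mu\in\N$, let $A_1,\ldots,A_\ell$ be disjoint sets of coordinates,
and let $q_1,\ldots,q_\ell$ be log-concave.
Under the probability measure proportional to $\mu\prod_jq_j(N_{A_j})$, assumed nonzero,
the vector $(N_{A_1},\ldots,N_{A_\ell})$ is NA and its sum has a log-concave law.
In particular, the triangle $a(m,k)=\mu(N_{A_1}=k,\,N_{A_2}=m-k)$ is double PLC.
\end{cor}
\begin{proof}
By taking limits we may assume that $\mu$ is representable.
Merge the terminals in each $A_j$ and reweight the result by $q_j$.
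Merge the remaining terminals with $o$.
Proposition~\ref{netNA} gives NA.
Then merge the $\ell$ new terminals and apply Theorem~\ref{rhombus} with $u=v$.
\end{proof}

For instance, throw balls independently into urns, each ball with its own distribution.
The indicators ``ball $b$ lands in urn $j$'' have a law in $\N$,
namely a product of truncated product measures.
So the urn loads are NA after being conditioned to lie in arbitrary intervals.
This gives the extension to nonidentical balls asked for in~\cite{KN12}.
By the corollary, independence of the balls can be replaced by membership of their joint law in $\N$.

The next application alternates (P3) and (P4) indefinitely.
Consider the symmetric exclusion process with reservoirs on $\{0,1\}^n$.
Coordinates $i$ and $j$ are exchanged at rate $c_{ij}\ge 0$,
and coordinate $i$ is replaced at rate $\kappa_i\ge 0$ by an independent Bernoulli variable of mean $\rho_i$.
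Denote the state at time $t$ by $\eta_t$.

\begin{cor}
Suppose that the law of $\eta_0$ belongs to $\N$;
for example, let it be a product measure, or a product of exchangeable ULC measures.
Condition on the event that $a\le|\eta_s|\le b$ for all $0\le s\le t$, assumed to have positive probability.
Then the law of $\eta_t$ belongs to $\N$, and is therefore NA.
The same holds for any limit of these laws as $t\to\infty$.
\end{cor}
\begin{proof}
Running one exchange alone for a fixed time is an instance of (P3).
Running one reservoir alone amounts to taking the product with a Bernoulli measure,
applying (P3), and discarding the extra coordinate.
By the Lie--Trotter product formula and (P5), the full evolution preserves $\N$.
Conditioning at the times $jt/2^m$, $0\le j\le 2^m$, inserts finitely many truncations.
As $m\to\infty$ the conditioning events decrease to the stated event, since paths are right-continuous.
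Now use (P5).
\end{proof}

We do not claim that $\N$ contains every strongly Rayleigh measure.
Nevertheless, a separate argument shows that all of them stay NA under (P4).
We use the following facts.
Stability is preserved by the substitution $z_i\mapsto z_i+\ep$ and the operator $1+\ep\partial_i$ for real $\ep$,
and by giving a variable a real value, unless the result is zero (see~\cite{Wag11}).
A real stable polynomial $a+bz_1+cz_2+dz_1z_2$ satisfies $ad\le bc$ \cite[Theorem 5.6]{Bra07}.
The homogenization of a stable polynomial with nonnegative coefficients is stable \cite[Theorem 4.5]{BBL09}.
Finally, a strongly Rayleigh measure has property (iii) of Theorem~\ref{main} \cite[Theorem 4.19]{BBL09}.

\begin{thm}\label{SR}
Let $\mu$ be strongly Rayleigh and let $q$ be log-concave.
Then the probability measure proportional to $q(|x|)\mu(x)$, assumed nonzero, is NA.
It remains NA under conditioning and external fields.
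\end{thm}
\begin{proof}
Conditioning and external fields commute with rank rescaling and preserve the strongly Rayleigh property,
so only the first assertion needs proof.
We apply Lemma~\ref{FM} to the laws of $(X_1,\ldots,X_n,n-|X|)$ under all measures of the stated form.
Condition (a) is clear.
Condition (b) for a pair involving the last coordinate follows from property (iii) for $\mu$.
It remains to show that $\Cov(X_1,X_2)\le 0$.

The polynomial
$$\sum_x\mu(x)z_1^{x_1}z_2^{x_2}y^{n-|x|}=a(y)+b(y)z_1+c(y)z_2+d(y)z_1z_2$$
is stable.
Let $L$ be the linear functional with $L(y^m)=q(n-m)$.
We have to prove that $L(a)L(d)\le L(b)L(c)$.
By continuity we may make two perturbations.
First replace each $z_i$ by $z_i+\ep$ in the generating polynomial of $\mu$, where $\ep>0$.
Then $\deg a=n$, while $\deg b,\deg c\le n-1$ and $\deg d\le n-2$.
Next apply $(1+\ep\partial_y)^n$.
Each factor $1+\ep\partial_y$ lowers the multiplicities of the old zeros of $a$ by one and creates only simple new zeros.
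So we may assume that $a$ has distinct zeros $-\la_1,\ldots,-\la_n$, with $\la_j\ge 0$.

Since $bc-ad\ge 0$ on the real line, there is a complex polynomial $h$ of degree at most $n-1$
such that $bc-ad=|h|^2$ there.
Put $a_j=a/(y+\la_j)$ and $a_{jk}=a_j/(y+\la_k)$ for $j\ne k$, and expand
$$b=\sum_j b_ja_j,\qquad c=\sum_j c_ja_j,\qquad h=\sum_j h_ja_j$$
with constant coefficients.
Stability of $a+bz_1$ gives $\operatorname{Im}(b/a)\le 0$ in the upper half-plane, so $b_j\ge 0$.
Likewise $c_j\ge 0$.
Evaluating $bc-ad=|h|^2$ at $-\la_j$ gives $|h_j|^2=b_jc_j$.
Hence
$$d_{jk}:=b_jc_k+b_kc_j-2\operatorname{Re}(h_j\bar h_k)\ge 0 .$$
Now $ad=bc-|h|^2=\sum_{j<k}d_{jk}a_ja_k$, so $d=\sum_{j<k}d_{jk}a_{jk}$.
It follows that
$$L(b)L(c)-L(a)L(d)=|L(h)|^2+\sum_{j<k}d_{jk}\left[L(a_j)L(a_k)-L(a)L(a_{jk})\right].$$
Fix $j<k$ and put $m_i=L(y^ia_{jk})$. The expression in brackets equals
$$(m_1+\la_km_0)(m_1+\la_jm_0)-\left(m_2+(\la_j+\la_k)m_1+\la_j\la_km_0\right)m_0=m_1^2-m_0m_2 .$$
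The coefficients of $a_{jk}$ are log-concave, since it is a product of linear factors with nonnegative coefficients.
The numbers $m_2,m_1,m_0$ are consecutive terms of their convolution with $q$.
Thus $m_1^2\ge m_0m_2$, as required.
\end{proof}

In particular, a determinantal measure with Hermitian kernel is NA
after its number of points is conditioned to lie in any interval.

\section{Concluding remarks}
\hspace*{\parindent}
Neither of our two hypotheses can be weakened.
If rescaling $n$ fair coins by a positive sequence $q$ gives a measure that is NA under all conditionings,
then $q$ is log-concave on $\{0,\ldots,n\}$, by the last step in the proof of Theorem~\ref{main}.
For a single gate, negative correlation of ports $0$ and $1$ under all external fields says that
$$p_{01}p_{23}z_2z_3\le(p_{02}z_2+p_{03}z_3)(p_{12}z_2+p_{13}z_3)\qquad(z_2,z_3>0),$$
and this is one of the three inequalities in the triangle condition.

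One question remains open.
Does Theorem~\ref{main}~(i) still hold if all strongly Rayleigh measures are admitted as starting points?
Theorem~\ref{SR} covers one rescaling, and hence any sequence of the operations (P2), (P3) and (P4),
since (P4) commutes with the other two.
We have not been able to treat a rescaling followed by a projection and a second rescaling.

\end{document}
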